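\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\q}{\mathfrak q}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}

\begin{document}
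\title[Reduction of homological multiplicities to depth zero]{Reduction to depth zero for homological multiplicities of $p$-adic spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine homogeneous spherical variety of a reductive $p$-adic group $G$, with $p$ large. We show that every homological multiplicity $\dim\Ext^i_G(\Sc(X),\pi)$ of an irreducible representation is a finite sum of homological multiplicities of a depth-zero representation of a twisted Levi subgroup. The latter are attached to symplectic slices of $T^*X$, and they involve Weil representations and generalized Whittaker models. We therefore prove the theorem for all coisotropic Whittaker inductions, a class that contains the hyperspherical varieties. It follows that the homological multiplicities are bounded independently of $\pi$.
\end{abstract}
\maketitle
\tableofcontents

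\section{Introduction}

Let $G$ be a connected reductive group over a finite extension $F$ of $\mathbb Q_p$, with valuation $v$ normalized by $v(F^\times)=\mathbb Z$. Let $H$ be a reductive spherical subgroup and $X=G(F)/H(F)$. Following Prasad \cite{Pra}, Aizenbud and Sayag \cite{AS} studied the homological multiplicities $\dim\Ext^i_G(\Sc(X),\pi)$. They proved that these are finite when the ordinary multiplicities are, and that their alternating sum is constant in families. The basic problem is to determine them.

For large $p$, the representation theory of $G$ reduces to the depth-zero representation theory of its twisted Levi subgroups \cite{AFMO,DF}. In this paper we prove that the multiplicity problem reduces in the same way, in every homological degree.

The reduction leads out of the class of homogeneous spaces, so we work with a larger class. A \emph{datum} $D=(G,H,\iota,V)$ consists of an $\mathfrak{sl}_2$-triple $\iota$ in $\g$, a reductive subgroup $H$ centralizing $\iota$, and a symplectic representation $V$ of $H$. It defines a Hamiltonian $G$-variety $M$, a subgroup $L=HU$ with $U$ unipotent, and a notion of Weil representation $\omega$ of $L$ (see \S\ref{ss:data}). Put
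$$m^i_{D,\omega}(\pi):=\dim H_i(L,\pi\otimes\omega)=\dim\Ext^i_G(\ind_L^G\omega,\tilde\pi).$$
We consider \emph{spherical} data. They include all data with $M$ coisotropic. In particular they include the reductive spherical pairs, for which $\iota=0$, $V=0$ and $M=T^*(G/H)$, and the hyperspherical varieties of \cite{BZSV}. We take $\omega$ to be \emph{tame}. For a spherical pair this means that $\omega$ is a character of $H$ of depth zero, for example the trivial one.

Our main result is the following.

\begin{introtheorem}[See Theorem \ref{thm:main} for a more precise result]\label{A}
Let $D$ be a spherical datum over a number field $k$. There is a number $N$ such that the following holds whenever $F\supset k$, $p>Nv(p)$ and $\omega$ is tame. To every irreducible smooth representation $\pi$ of $G(F)$ one can attach a twisted Levi subgroup $G^0$, an irreducible depth-zero representation $\pi^0$ of $G^0(F)$, and finitely many spherical data $D_j$ for $G^0$ with tame Weil representations $\omega_j$, such that
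$$m^i_{D,\omega}(\pi)=\sum_j m^i_{D_j,\omega_j}(\pi^0)\qquad\text{for all }i\ge0.$$
The representation $\pi^0$ is obtained from $\pi$ by twisted Jacquet functors and a character twist. The pairs $(D_j,\omega_j)$ depend on $\pi$ only through the elements of $\g$ that define these operations.
\end{introtheorem}

The number $N$ does not depend on $\pi$ or on its depth. Thus the theorem covers all irreducible representations at almost all places of $k$.

The data $D_j$ are found by iterating a geometric construction. A point $z\in M$ with closed orbit has a \emph{descendant} $D_z$. Its ambient group is the centralizer of the semisimple part $\lambda_z$ of the moment of $z$. Its other members are the stabilizer of $z$, a triple through the nilpotent part of the moment, and the symplectic normal space of the orbit. One step of the reduction reads as follows.

\begin{introtheorem}[See Theorem \ref{thm:step}]\label{B}
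Under the same assumptions, let $r>0$ be a possible depth. There are a finite set $\cZ_r$ of points of $M(F)$ with closed orbits, and tame Weil representations $\omega_z$ for their descendants, such that
$$H_*(L,\pi\otimes\omega)\cong\bigoplus_{z\in\cZ_r}H_*(L_z,\J_{\lambda_z}(\pi)\otimes\omega_z)$$
for every smooth representation $\pi$ of depth at most $r$. Here $\J_\lambda$ is the twisted Jacquet functor of \S\ref{sec:J}.
\end{introtheorem}

We do not assume that multiplicities are finite. Instead we deduce:

\begin{introtheorem}[See \S\ref{sec:red}]\label{C}
For $D$ and $F$ as in Theorem \ref{A}, the sum $\sum_i m^i_{D,\omega}(\pi)$ is bounded independently of the irreducible representation $\pi$ and of the tame $\omega$.
\end{introtheorem}

The closest earlier result is the formula of Hakim and Murnaghan \cite{HM} (see also \cite{HL}). It treats $i=0$, supercuspidal $\pi$ and symmetric $H$, under weaker assumptions on $p$. In that case the descendants are again symmetric pairs. Boundedness of ordinary multiplicities of symmetric pairs for large $p$ is due to Dagan \cite{Dag}. Over finite fields, Wang \cite{Wa} related Lusztig's Jordan decomposition to an instance of relative Langlands duality. We do not treat small $p$, positive characteristic, or spherical subgroups that do not come from a datum.

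The proof has two parts. We first localize the homology near finitely many closed orbits in $M$. This uses Morse theory on buildings, as in \cite{BS} (see also \cite{BKV}), and the approximation of Whittaker models by compact subgroups due to Rodier and to M\oe glin and Waldspurger \cite{MW}. We then quantize Losev's symplectic slice theorem \cite{Lo1}. The slice isomorphism is not linear, but it is affine on small enough balls, and on these the lattice model of the Weil representation applies. The use of vectors localized in $\g^*$ is in the spirit of \cite{NV}.

\subsection{Structure of the paper}
In \S\ref{sec:prel} we introduce data, their integral structures and a Morse lemma. In \S\ref{sec:J} we construct $\J_\lambda$. The localization is carried out in \S\ref{sec:loc}. In \S\ref{sec:quant} we quantize the slice theorem and prove Theorem \ref{B}. Theorems \ref{A} and \ref{C} are proved in \S\ref{sec:red}. Appendix \ref{app} constructs slices over the ring of integers.

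\section{Preliminaries}\label{sec:prel}

We use the same letter for an $F$-variety and its set of $F$-points. Let $\varpi$ be a uniformizer, and $\psi$ a character of $F$ that is trivial on $\mathfrak p_F$ but not on $\mathcal O_F$. A group written as a subscript denotes coinvariants.

We use two facts from \cite{MP1,MP2}. If all irreducible subquotients of $\pi$ have depth less than $t$, then every character of $G_{y,t}/G_{y,t+}$ in $\pi$ is represented by a nilpotent element. A representation generated by $G_{y,t+}$-fixed vectors, for varying $y$, has all its subquotients of depth at most $t$.

\subsection{Data and their multiplicities}\label{ss:data}
Let $D=(G,H,\iota,V)$ be a datum, with $\iota=(e,h,f)$ possibly zero and $H$ possibly disconnected. We include in $D$ an invariant form $(\,,)$ on $\g$ that is non-degenerate on the Lie algebra of every reductive subgroup, such as a trace form. Let $\g=\bigoplus\g_i$ be the grading by $\ad h$. Put
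$$U=\exp\g_{\ge1},\qquad L=HU,\qquad W=V\oplus\g_1,\qquad \Xi=\g\times W,$$
where $\g_1$ has the symplectic form $\langle a,b\rangle=-(f,[a,b])$. The group $L$ is unimodular.

There is a homomorphism $b\mapsto(A_b,u_b,\tau_b)$ from $\fl$ to the semidirect product of $\mathfrak{sp}(W)$ and the Heisenberg algebra $W\oplus F$. On $\h$ it is the linear action, and it sends $b\in\g_{\ge1}$ to $(0,b_1,-(f,b))$. So $L$ acts affinely on $W$ and on $\Xi$. For $z=(\xi,w)\in\Xi$ and $b\in\fl$ put
$$z(b)=(\xi,b)+\tfrac12\langle A_bw,w\rangle+\langle u_b,w\rangle+\tau_b.$$
Let $Z$ (respectively $\tilde Z$) be the set of $z$ that vanish on $\fl$ (respectively on $\g_{\ge1}$). Put $\tilde S=(f+\g^e)\times V$ and $S=\tilde S\cap Z$. Projection identifies $\tilde Z$ with $(f+\g_{\ge-1})\times V$. Hence, by \cite[Lemma 2.1]{GG}, the action gives isomorphisms
\begin{equation}\label{eq:GG}
U\times\tilde S\cong\tilde Z,\qquad U\times S\cong Z.
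\end{equation}
We identify $S$, by projection, with the $H$-module $(\g^e\cap\h^\perp)\oplus V$. Its origin is $(f,0)$, which we denote by $f$. Let $\mathbb G_m$ act on $\Xi$ with weight $i+2$ on $\g_i$ and weight $1$ on $W$. Its weights on $\tilde S$ are positive.

Put $M=G\times^HS$. The $1$-form
\begin{equation}\label{eq:alpha}
\tilde\alpha=(\xi,g^{-1}dg)+\tfrac12\langle w,dw\rangle
\end{equation}
on $G\times\Xi$, restricted to $G\times S$, descends to a $G$-invariant form $\alpha$ on $M$. Then $(M,d\alpha)$ is the symplectic reduction of $G\times\Xi$ by $L$, and its moment map is $\mu[g,\xi,w]=\Ad(g)\xi$.

\begin{definition}
The datum is \emph{spherical} if every geometric point $(\xi,w)\in S$ with $\xi$ nilpotent is $H$-unstable, that is, has the origin in its orbit closure. Equivalently, $S/\!/H\to\g/\!/G$ is finite.
\end{definition}

If $M$ is coisotropic then $D$ is spherical, by the equidimensionality of the invariant moment map \cite[Theorem 1.1 and \S3]{Lo2}.

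Let $\omega$ be the irreducible smooth representation of the Heisenberg group with $\omega(w)\omega(w')=\psi(\frac12\langle w,w'\rangle)\omega(w+w')$. A \emph{Weil representation} for $D$ is $\omega$ together with a compatible smooth action of $H$. It is then a representation of $L$. By Frobenius reciprocity, $H_i(L,\pi\otimes\omega)^*\cong\Ext^i_G(\ind_L^G\omega,\tilde\pi)$ (cf.\ \cite[\S2.1 and Appendix A]{AS}).

\subsection{Descendants}
Let $z=(\xi,w)\in S\subset M$ have closed $H$-orbit, and let $\xi=\lambda_z+f'$ be the Jordan decomposition. The \emph{descendant} $D_z=(G',H',\iota',V')$ is given by
$$G'=Z_G(\lambda_z),\qquad H'=H_z,\qquad V'=(\g z)^\perp/(\g z\cap(\g z)^\perp),$$
where $\g z\subset T_zM$, and by an $H'$-invariant triple $\iota'=(e',h',f')$ in $\g'$. Primes will denote objects attached to $D_z$. Since $\h'$ kills $w$ we have $\xi\perp\h'$, and so $\lambda_z\perp\h'$.

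Descendants of a spherical datum are spherical. Indeed, the slice theorem \cite{Lo1} identifies $S'/\!/H'$ near its origin with $S/\!/H$ near $z$, compatibly with the moment maps after a shift by $\lambda_z$. So the origin is isolated in its fiber over $\g'/\!/G'$, and that fiber is a cone.

\begin{example}
Let $H=GL_1$ be embedded diagonally in $G=GL_2\times GL_1$, so that $S\cong\mathfrak{gl}_2$. If $z$ is diagonal with distinct eigenvalues, then $G'$ is a torus, $H'=H$ and $\dim V'=2$. If $z$ has a double eigenvalue and $z_{12}z_{21}\ne0$, then $G'=G$, $H'=1$ and $\iota'$ is regular. Thus both Weil representations and Whittaker models occur already in this case.
\end{example}

\subsection{Models and valuations}
Fix a spherical datum $D_0$ over a number field $k$, spread out over $\mathcal O_k[1/N]$. A \emph{model of type $(D_0,d)$} for a datum $D$ over $F$ consists of a Galois extension $E\supset k$ of $F$ of degree at most $d$, and an isomorphism $D_E\cong(D_0)_E$ under which the Galois group preserves the $\mathcal O_E$-structure. For example, $(D_0)_F$ has a model if $F\supset k$.

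From now on $D$ has a model. \emph{Bounded} means bounded in terms of its type. We assume $p>Nv(p)$, where $N$ is bounded but as large as needed, and we freely replace $E$ by an extension of bounded degree. Then:
\begin{itemize}
\item $E/F$ is tame, of degree prime to $p$, and splits our groups;
\item \eqref{eq:GG} holds over $\mathcal O_E$, and the reduction of $D$ is spherical;
\item $\exp$ identifies Moy--Prasad lattices of positive depth with the corresponding groups.
\end{itemize}
We call a number, or a point of a building, \emph{rational} if its coordinates have bounded denominators. Depths of irreducible representations are rational. We fix positive constants, independent of $F$, with
$$\delta:=v(p)/(p-1)\ll\gamma\ll\beta\ll\eps\ll1,$$
where $\ll$ means smaller by a sufficiently large bounded factor. In particular $\eps$ is small compared with the positive depths and with the positive elements of $v(E^\times)$.

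The extended building $\B(H)$ is the set of Galois fixed points in $\B(H_E)$. A point $x\in\B(H)$ defines a valuation $v_x$ on each $H$-module with an integral structure, and $x\mapsto v_x(u)$ is concave. For real $t$ put
$$v_{x,t}=v_x+it/2\ \text{ on }\g_i,\qquad v_{x,t}=v_x+t/2\ \text{ on }W,$$
$$v_{x,t}(\xi,w)=\min\bigl(v_{x,t}(\xi)+t,\ v_{x,t}(w)\bigr)\ \text{ on }\Xi.$$
On $\g$ this is the Moy--Prasad valuation of a point of $\B(G)$. We write $\g_{x,t}(a)$, $\Xi_{x,t}(a)$, $S_{x,t}(a)$ and so on for the lattices $v_{x,t}\ge a$, and we use $a+$ for strict inequality. We write $G_{x,t}(a)$ for the Moy--Prasad groups, and $L_{x,t}(a)$, $U_{x,t}(a)$, $H_x(a)$ for their intersections with subgroups.

If $(x,t)$ is rational, then over $E$ it is conjugate under $H\times\mathbb G_m$ to the base point. So its lattices form another model, in which the pairings are multiplied by $\varpi^t$. \emph{Reduction} always refers to such a model. The same conjugation, over a larger valued field, shows that equivariant estimates valid at one point $x$ are valid at all points. We will use the following form of the Hilbert--Mumford criterion:
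\begin{equation}\label{eq:HM}
\text{if $v_x(u)\ge a$ and $\varpi^{-a}u$ has unstable reduction, then $v_{x'}(u)>a$ for some $x'\in\B(H)$.}
\end{equation}
Indeed, the points $x'\in\B(H_E)$ with this property form a non-empty convex Galois stable set, and such a set has a Galois fixed point.

A Weil representation is \emph{tame} if $H_x(0+)$ acts trivially on $\omega^{W_{x,0}(0+)}$ for all $x$. Then $\omega(k)\omega(u)\phi=\omega(ku)\phi$ for $k\in H_x(0+)$ and $\phi$ in this space. It follows that, for $c\ge0$,
\begin{equation}\label{eq:tame}
H_x(2c+)\text{ acts trivially on }\omega^{W_{x,0}(c+)}.
\end{equation}

\subsection{Good points}\label{ss:good}
Fix a rational $r>0$ and omit it from the subscripts. Let $z\in S$ have closed orbit. Write $\g=\g'\oplus\q$ orthogonally, and let $Y$ be the germ of $\mu^{-1}(\g')$ at $z$. Then $T_zM=\q z\oplus T_zY$ is an orthogonal sum of symplectic spaces.

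We call $z$ \emph{good} if $z\in S_x(0)$ for some rational $x$, and the following hold in the model of $(x,r)$. All objects are required to be defined over $F$.
\begin{enumerate}
\item[(G1)] $H'$ is reductive over $\mathcal O_E$, and there is an $H'$-stable direct summand $P\subset S$ such that $H\times^{H'}(z+P)\to S$ is strongly \'etale at $z$ over $\mathcal O_E$, in the sense of \cite{Lu}.
\item[(G2)] The non-zero eigenvalues of $\ad\lambda_z$ have valuation $-r$. The datum $D_z$ has a model whose valuations $v_{x,r}$ are those induced from $D$. The type of this model, and the integral $H'$-module $P$, belong to a finite list that depends only on $(D_0,d)$.
\item[(G3)] There is an $H'$-equivariant symplectic isomorphism $T_{f'}M'\to T_zY$ that preserves valuations and commutes with the maps from $\g'$.
\end{enumerate}

The next proposition is proved in Appendix \ref{app}. Let $P_x^{\rm un}\subset P_x(0)$ be the set of vectors with unstable reduction.

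\begin{proposition}\label{prop:good}
There is a finite set $\cZ_r$ of good points, of size bounded in terms of $F$ and the type, with the following properties.
\begin{enumerate}
\item It contains $f$, with $P=S$. Its other points do not have unstable reduction.
\item For $z\in\cZ_r$ we have $\{x:z\in S_x(0)\}=\B(H')$.
\item The map $(k,x,n)\mapsto(kx,k(z+n))$ is a bijection
$$\coprod_{z\in\cZ_r}H\times^{H'}\{(x,n):x\in\B(H'),\ n\in P^{\rm un}_x\}\to\{(x,s):s\in S_x(0)\}.$$
\item For $x\in\B(H')$, $n\in P^{\rm un}_x$ and $a>0$, the action gives a bijection
$$L_x(a)\times^{H'_x(a)}(z+n+P_x(a))\to Z\cap(z+n+\Xi_x(a)).$$
The same holds with $a+$ in place of $a$, for $a\ge0$.
\end{enumerate}
\end{proposition}

\subsection{A Morse lemma}
Let $\Delta$ be a Euclidean building, or its product with an interval. Let an $l$-group $\Gamma$ act on it with compact open stabilizers $\Gamma_b$. We use invariant locally finite decompositions of $\Delta$ into compact polytopes, whose stabilizers fix them pointwise.

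A \emph{coefficient system} $A$ is an equivariant family of vector spaces $A_b$, constant on cells, with compatible maps $A_{b'}\to A_b$ for $b'$ near $b$. Let $H^\Gamma_*(\Delta,A)$ be the homology of the $\Gamma$-coinvariants of its cellular chain complex. It is unchanged by subdivision, and it depends only on the system of spaces $(A_b)_{\Gamma_b}$. If $A$ is the constant system of a smooth representation, it equals $H_*(\Gamma,A)$.

The following is an equivariant form of the Morse lemma of \cite{BB}.

\begin{lemma}\label{lem:morse}
Let $\nu$ be an invariant convex function on $\Delta$, affine on cells, whose values at the vertices form a closed discrete set with minimum $\nu_0$. Suppose that every cell on which $\nu$ is a constant larger than $\nu_0$ has an interior point $b$ with the following property. There is a finite $\Gamma_b$-equivariant family of spaces $A^j$ and of germs $\Delta^j$ of convex subcomplexes at $b$, such that
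\begin{enumerate}
\item $(A_{b'})_{\Gamma_{b'}}\cong\bigl(\bigoplus_{j:\,b'\in\Delta^j}A^j\bigr)_{\Gamma_{b'}}$ for $b'$ near $b$, compatibly with the transition maps and with $\Gamma_b$;
\item each $\Delta^j$ contains points where $\nu<\nu(b)$.
\end{enumerate}
Then $H^\Gamma_*(\{\nu=\nu_0\},A)\to H^\Gamma_*(\Delta,A)$ is an isomorphism.
\end{lemma}

\begin{proof}
The \emph{top face} of a cell is the face on which $\nu$ is maximal. Filter the relative chain complex by the maximum of $\nu$, and then by the dimension of the top face. Let $\tau\ni b$ be a top face. Its contribution is the space of $\Gamma_b$-coinvariants in $\bigoplus_jA^j\otimes C^j$. Here $C^j$ is, up to a shift, the augmented chain complex of the descending link of $\tau$ in $\Delta^j$. This link is homotopy equivalent to the intersection of $\Delta^j\cap\{\nu<\nu(b)\}$ with a small ball around $b$. That set is non-empty and convex, so $C^j$ is acyclic. Coinvariants under a compact group are exact, and the lemma follows.
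\end{proof}

\section{The twisted Jacquet functor}\label{sec:J}

In this section we construct the functor that passes from $G$ to a twisted Levi subgroup. It is a one-step version of the constructions of \cite{Yu,DF}. We include proofs because we need it in this precise form.

Call a semisimple $\lambda\in\g$ \emph{generic of depth $r$} if all non-zero eigenvalues of $\ad\lambda$ have valuation $-r$. Central elements are allowed. Put $G'=Z_G(\lambda)$, $\g=\g'\oplus\q$ and $t=r-\gamma$. Two generic elements are \emph{close} if they have the same centralizer and their difference has valuation larger than $-r$. Let $\varphi_\lambda$ be a character of $G'$, factoring through its maximal torus quotient, with $\varphi_\lambda(\exp a)=\psi((\lambda,a))$ on all $\g'_{y,0+}$.

Give $\q$ the symplectic form $(\lambda,[a,b])$, and let $\omega_\lambda$ be its Heisenberg representation. The group $G'$ commutes with the invertible semisimple element $\ad\lambda\in\mathfrak{sp}(\q)$. So it acts through a product of unitary and general linear groups, over which the metaplectic extension by $\mathbb C^\times$ splits \cite[Chapter 3]{MVW}. A splitting is a genuine character of the double cover of $G'$. After twisting it and raising it to a power of $p$, we may assume that it has finite order prime to $p$. The splitting then agrees on pro-$p$ subgroups with that of the lattice model. We fix it. Thus $G'$ acts on $\omega_\lambda$, and $G'_{y,0+}$ acts trivially on
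$$\eta_y:=\omega_\lambda^{\q_{y,r/2+}},\qquad y\in\B(G').$$

Put
$$K_y=\exp(\g'_{y,t+}\oplus\q_{y,r/2}),\qquad K_y^+=\exp(\g'_{y,t+}\oplus\q_{y,r/2+}).$$
By the Campbell--Hausdorff formula, $\exp(a+b)\mapsto\psi((\lambda,a))\omega_\lambda(b)$ is a representation of $K_y$ on $\eta_y$. It is the unique irreducible representation that contains the character $\psi((\lambda,\log\cdot))$ of $K_y^+$. Let $\ee_y$ be the idempotent of this character. For a smooth representation $\pi$ of $G$ put $\cC_y=\Hom_{K_y}(\eta_y,\pi)$, so that $\ee_y\pi=\cC_y\otimes\eta_y$.

If $y_1$ is near $y$, then $\eta_y$, extended to $G'_{y_1,t+}K_y$ by $\varphi_\lambda$, is induced from $\eta_{y_1}$. So $\cC_{y_1}$ is the $\varphi_\lambda$-eigenspace of $G'_{y_1,t+}$ in $\cC_y$. This makes $\cC$ a $G'$-equivariant coefficient system. We define $\J_\lambda(\pi)$ to be its ordinary homology $H_0(\B(G'),\cC)$, a smooth representation of $G'$.

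\begin{proposition}\label{prop:J}
$ $
\begin{enumerate}
\item $\cC_y$ maps isomorphically onto the $\varphi_\lambda$-eigenspace of $G'_{y,t+}$ in $\J_\lambda(\pi)$. In particular $\J_\lambda(\pi)\otimes\varphi_\lambda^{-1}$ has depth less than $r$.
\item If $\pi$ is irreducible, then $\J_\lambda(\pi)$ is irreducible or zero.
\item If $\pi$ is irreducible and $\J_{\lambda_1}(\pi),\J_{\lambda_2}(\pi)\ne0$, for the same $r$, then $\lambda_2$ is close to a conjugate of $\lambda_1$.
\item If $\pi$ is irreducible of depth $r$, then $\J_\lambda(\pi)\ne0$ for some $\lambda$ generic of depth $r$.
\end{enumerate}
\end{proposition}

For the proof we need a version of the intertwining theorem of \cite{Yu}.

\begin{lemma}\label{lem:int}
Let $\ee_x$ and $\ee_y$ be attached to $\lambda_1$ and $\lambda_2$. If $\ee_xg\ee_y\ne0$, then $g\in K_xg_1K_y$ with $\Ad(g_1)\lambda_2$ close to $\lambda_1$. If moreover $\lambda_1=\lambda_2$, then $g_1\in G'$.
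\end{lemma}

\begin{proof}
The two characters agree on $K_x^+\cap gK_y^+g^{-1}$. Hence the coset $\lambda_1+\g'_{1,x,-t}+\q_{1,x,-r/2}$ meets the $g$-conjugate of the analogous coset of $\lambda_2$. The map $\ad\lambda_1:\q_{1,x,a}\to\q_{1,x,a-r}$ is bijective for all $a$. So, by successive approximation, each element of the first coset is $K_x$-conjugate into $\lambda_1+\g'_{1,x,-t}$, and likewise for the second coset.

We obtain $g_1\in K_xgK_y$ with $\Ad(g_1)X_2=X_1$, where $X_i-\lambda_i\in\g'_i$ has depth at least $-t$. Now $\g'_i$ is the sum of the generalized eigenspaces of $\ad X_i$ whose eigenvalues have valuation larger than $-r$. The projection of $X_i$ to the center of $\g_i'$ is close to $\lambda_i$. This proves the first assertion. The second holds because, for large $p$, the stabilizer in the Weyl group of the reduction of $\varpi^r\ad\lambda_1$ is the Weyl group of $G'$.
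\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:J}]
(1) Apply Lemma \ref{lem:morse} to $\Delta=\B(G')$, $\Gamma=G'_{y,t+}$ and $A=\cC\otimes\varphi_\lambda^{-1}$. Take for $\nu$ the distance from $y$ in a Weyl invariant polyhedral norm. Under $G'_{x,t}$ the space $A_x$ decomposes into eigenspaces $A^X$, indexed by $X\in\g'_{x,-t}/\g'_{x,(-t)+}$. For $x'$ near $x$, the space $A_{x'}$ is the sum of those with $X\in\g'_{x',-t}$. The coinvariants of $A^X$ under $\Gamma\cap G'_{x,t}$ vanish unless $X$ has a representative in $\g'_{y,-t}$. For such a representative, the convex set $\Delta^X=\{x':X\in\g'_{x',-t}\}$ contains $y$. The lemma gives $A_y\cong(\J_\lambda(\pi)\otimes\varphi_\lambda^{-1})_\Gamma$, as required.

(2) Let $\tau\subset\J_\lambda(\pi)$ be a non-zero subrepresentation. Put $\pi_y=(\tau\cap\cC_y)\otimes\eta_y\subset\ee_y\pi$. By (1), some $\pi_y$ is non-zero. If one of $x,y$ is near the other, then $\ee_x\pi_y\subset\pi_x$.

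For $x_1$ on the segment $[x,y]$, the root space decomposition over a splitting field gives $K^+_{x_1}=(K^+_{x_1}\cap K^+_x)(K^+_{x_1}\cap K^+_y)$. Hence $\ee_x\ee_y=\ee_x\ee_{x_1}\ee_y$. By subdividing the segment we get $\ee_x\pi_y\subset\pi_x$ for all $x,y$. Lemma \ref{lem:int} now gives $\ee_xg\pi_y\subset\pi_x$ for all $g\in G$. Since $\pi$ is irreducible, $\pi_x=\ee_x\pi$ for all $x$. The spaces $\cC_x$ span $\J_\lambda(\pi)$, so $\tau=\J_\lambda(\pi)$.

(3) By irreducibility some $\ee_xg\ee_y$ is non-zero. Apply Lemma \ref{lem:int}.

(4) By \cite[\S2.4]{KM}, $\pi$ contains the character of $G_{y,r}/G_{y,r+}$ given by some generic $\lambda$, with $y\in\B(G')$. We may take $y$ rational, and then $\g'_{y,t+}=\g'_{y,r}$. Its eigenspace contains a character of $G_{y,r/2+}$, given by an element of $\lambda+\g_{y,(-r)+}$. As in Lemma \ref{lem:int}, this element is $G_{y,0+}$-conjugate into $\lambda+\g'_{y,(-r)+}$. Hence $\ee_y\pi\ne0$.
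\end{proof}

\section{Localization of homological multiplicities}\label{sec:loc}

In this section we show that the homology is concentrated near the points of $\cZ_r$. Let $\omega$ be tame and put $\Pi=\pi\otimes\omega$.

Let $z=(\xi,w)\in\Xi_{x,t}(0)$ and $0\le a\le\eps$. The ball $z+\Xi_{x,t}(a)$ corresponds to the character
$$(\exp b,u)\mapsto\psi\bigl((\xi,b)+\langle u,w\rangle\bigr)\quad\text{of}\quad G_{x,t}((t-a)+)\times W_{x,t}((t-a)+).$$
Denote its eigenspace by $\Pi[z+\Xi_{x,t}(a)]$. Define $\Pi[z+\Xi_{x,t}(a+)]$ in the same way, using depth $t-a$. The eigenspace of a ball is the direct sum of the eigenspaces of the balls of radius $a+$ in it. Put
$$A_{x,t}=\Pi[\Xi_{x,t}(0)]_{U_{x,t}(0)},\qquad A^z_x=\Pi[z+\Xi_{x,r}(\eps)]_{L_{x,r}(\eps)}.$$

\begin{theorem}\label{thm:loc}
If $\pi$ is a smooth representation of depth at most $r$, then
$$H_*(L,\Pi)\cong H^H_*(\B(H),A_{\bullet,r})\cong\bigoplus_{z\in\cZ_r}H_*^{H'}(\B(H'),A^z).$$
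If the depth is less than $r$, then only $z=f$ contributes.
\end{theorem}

For the proof we need the following lemma.

\begin{lemma}\label{lem:die}
If the ball $z+\Xi_{x,t}(a+)$ does not meet $Z$, then its eigenspace has no coinvariants under $L_{x,t}(t-a)$. The same holds for $\tilde Z$ and $U$.
\end{lemma}

\begin{proof}
For $b\in\fl$ of positive depth, conjugation by $w$ gives
\begin{equation}\label{eq:conj}
\omega(\exp b)\,\omega(w)=\psi\bigl(\tfrac12\langle A_bw,w\rangle+\langle u_b,w\rangle+\tau_b\bigr)\,\omega(w)\,\omega\bigl(\exp(A_b,u_b+A_bw,0)\bigr).
\end{equation}
The eigenspace of our ball in $\omega$ is $\omega(w)\omega^{W_{x,t}(t-a)}$. If $b\in\fl_{x,t}(t-a)$, then the last operator in \eqref{eq:conj} is trivial on $\omega^{W_{x,t}(t-a)}$, by \eqref{eq:tame}. So $\exp b$ acts on the eigenspace in $\Pi$ by $\psi(z(b))$. If this character is trivial, we can change $\xi$ inside the ball so that $z$ vanishes on $\fl$. The proof for $U$ is the same.
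\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
We use decompositions with rational vertices on whose cells all our lattices are constant. In Lemma \ref{lem:morse} we take the points $b$ rational.

\emph{Step 1. The maps $A_{x,t}\to\Pi_U$ are injective, and their images increase with $t$ and exhaust $\Pi_U$.}

Let $b=(x,t)$ and let $b'$ be near $b$. By Lemma \ref{lem:die} and \eqref{eq:GG},
\begin{equation}\label{eq:loc}
A_{b'}=\bigoplus_{s\in\tilde S_{b'}(0)/\tilde S_b(0+)}\Pi[s+\Xi_b(0+)]_{U_b(0+)}.
\end{equation}
So $A_{b'}\to A_b$ is injective. It is bijective for $b'=(x,t')$ with $t'>t$, because the weights of $\tilde S$ are positive. Composing these maps and their inverses gives injections $A_{x,t_1}\to A_{x,t_2}$ over $\Pi_U$, for $t_1\le t_2$. If we identify coinvariants with invariants, this injection is averaging over $U_{x,t_2}(0)$. These groups exhaust $U$, so $A_{x,t_1}\to\Pi_U$ is injective.

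Let $\phi\in\Pi$. For large $t$, locally uniformly in $x$, it is fixed by $W_{x,t}(t+)$ and by $\exp(\g_{\le0}\cap\g_{x,t}(t+))$. By the Iwahori factorization, its projection to $\Pi[\Xi_{x,t}(0)]$ is then its average over $U_{x,t}(t+)$. This average has the same image in $\Pi_U$ as $\phi$.

\emph{Step 2. Proof of the first isomorphism.}

Let $R>r$ be an integer, $\Delta=\B(H)\times[r,R]$ and $\Gamma=H$. By \eqref{eq:loc} and Lemma \ref{lem:die}, condition (1) of Lemma \ref{lem:morse} holds with
$$A^s=\Pi[s+\Xi_b(0+)]_{L_b(0+)},\qquad\Delta^s=\{b':s\in S_{b'}(0)\},$$
where $s$ runs over the classes in $S_b(0)/S_b(0+)$ with $A^s\ne0$. The set $\Delta^s$ is convex, and for $t<R$ it contains points with larger $t$.

If $t>r$, it also contains points with smaller $t$. Indeed, the $\g$-component of $s$ defines a character of depth $t$ that occurs in $\pi$, so its reduction is nilpotent. Since $D$ is spherical, the reduction of $s$ is unstable. By \eqref{eq:HM}, $s\in S_{x',t}(0+)$ for some $x'$, and at $x'$ we can lower $t$.

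Lemma \ref{lem:morse}, with $\nu=t$ and with $\nu=-t$, shows that both ends of $\Delta$ have the same homology as $\Delta$. So the inclusion $A_{\bullet,r}\subset A_{\bullet,R}$ induces an isomorphism on $H_*^H(\B(H),-)$. By Step 1, the limit over $R$ is $H_*(H,\Pi_U)=H_*(L,\Pi)$.

\emph{Step 3. Decomposition at level $r$.}

From now on we omit $r$ from the subscripts. For $z\in\cZ_r$ and $x\in\B(H')$ put
$$B^z_{x,0}=\Bigl(\bigoplus_{n\in P_x^{\rm un}/P_x(0+)}\Pi[z+n+\Xi_x(0+)]_{L_x(0+)}\Bigr)_{H'_x}.$$
By Proposition \ref{prop:good}(3),(4), the $H$-orbits of pairs $(x,s\bmod S_x(0+))$ correspond to the $H'$-orbits of pairs $(x,n\bmod P_x(0+))$, as $z$ runs over $\cZ_r$. Moreover, the stabilizer of the first pair is the product of $H_x(0+)$ and the stabilizer of the second. So $B^z_{x,0}$ is a direct summand of $(A_{x,r})_{H_x}$. Already at the level of chain complexes,
$$H^H_*(\B(H),A_{\bullet,r})=\bigoplus_zH^{H'}_*(\B(H'),B^z_{\bullet,0}).$$
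If $\pi$ has depth less than $r$, then only unstable classes $s$ occur, as in Step 2. In that case only $z=f$ contributes.

\emph{Step 4. Contraction to $z$.}

For $0<a\le\eps$ put $B^z_{x,a}=\Pi[z+\Xi_x(a)]_{H'_xL_x(a)}$. With the maps induced by inclusions in $\Pi$, this extends $B^z$ to a coefficient system on $\B(H')\times[0,\eps]$. Let $b=(x,a)$ with $a<\eps$. By Lemma \ref{lem:die} and Proposition \ref{prop:good}(4), condition (1) of Lemma \ref{lem:morse} holds with
$$A^n=\Pi[z+n+\Xi_x(a+)]_{L_x(a+)},\qquad\Delta^n=\{(x',a'):n\in P_{x'}(a')\}.$$
Here $n$ runs over $P_x(a)/P_x(a+)$ if $a>0$, and over $P_x^{\rm un}/P_x(0+)$ if $a=0$.

In both cases the homogeneous generators of the $H'$-invariants on $P$ have positive valuation at $n$. These valuations lie in $v(E)$, so they exceed $\eps$ times the degree. Thus $\varpi^{-a}n$ has unstable reduction. By \eqref{eq:HM}, $\Delta^n$ contains points with $a'>a$. Lemma \ref{lem:morse} with $\nu=-a$ shows that the end $a=\eps$ has the same homology as the whole cylinder. The same description holds at $a=\eps$, and for $a>0$ the set $\Delta^n$ contains $(x,0)$. So the lemma with $\nu=a$ gives the same conclusion for the end $a=0$. Since $B^z_{x,\eps}=(A^z_x)_{H'_x}$, the theorem follows.
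\end{proof}

\section{Quantization of the slice theorem}\label{sec:quant}

The following is a more precise form of Theorem \ref{B}.

\begin{theorem}\label{thm:step}
Let $\omega$ be tame, and for each $z\in\cZ_r$ choose an element $\lambda=\lambda(z)$ close to $\lambda_z$. There are tame Weil representations $\omega_z$ for the data $D_z$ such that
$$H_*(L,\pi\otimes\omega)\cong\bigoplus_{z\in\cZ_r}H_*(L_z,\J_{\lambda(z)}(\pi)\otimes\omega_z)$$
for every smooth representation $\pi$ of depth at most $r$.
\end{theorem}

Fix $z=(\xi,w)\in\cZ_r$. In this section $x$ runs over $\B(H')$, we omit $r$ from the subscripts, and we subdivide $\B(H')$ as needed. We show that $A^z$ depends only on the germ of $M$ at $z$, and then we compare germs.

A power series over $F$, between $H'$-modules with integral structure, is \emph{regular} if it is $H'$-equivariant and its terms of degree $k$ have valuation at least $-Ck\delta$, with $C$ bounded. Its terms of low degree are then integral, and it converges on the balls of radius $\eps$, for every $x$. Regular series without constant term can be composed. They can be inverted when their linear part is an isomorphism of lattices.

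A \emph{$G$-germ} is such a module $T$ with an $H'$-invariant $1$-form $\alpha$ and a regular action of the formal group of $G$. We require that $\varpi^r\alpha$ be regular, that $\varpi^rd\alpha$ be a perfect pairing at $0$, and that the action preserve $\alpha$ and extend the action of $\h'$. Then $G_x(\eps)$ acts on $T_x(\eps)$. For example, $M$ near $z$ is a $G$-germ in the coordinates $(a,n)\mapsto[\exp a,z+n]$, where $a\in(\h')^\perp$ and $n\in P$.

Put $\rho=r/2-\beta$, and call the cosets of $T_x(\rho)$ in $T_x(\eps)$ \emph{boxes}. The annihilator of $T_x(\rho)$ is $T_x(\rho^*)$, where $\rho^*=(r/2+\beta)+$.

\begin{definition}
A \emph{quantization} of the germ consists of:
\begin{itemize}
\item the Heisenberg representation $\omega_T$ of $(T,d\alpha_0)$, with an action of $H'$ that is tame, in the sense that $H'_x(0+)$ fixes $\omega_T^{T_x(r/2+)}$ pointwise;
\item an $H'$-equivariant coefficient system $Q_x$ of representations of $G_x(\eps)$;
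\item maps $\kappa_m:\mathcal E_x\to Q_x$ for $m\in T_x(\eps)$, where $\mathcal E_x=\omega_T^{T_x(\rho^*)}$.
\end{itemize}
The maps $\kappa_m$ must be compatible with $H'$ and with the transition maps, and must satisfy:
\begin{enumerate}
\item[(Q1)] $g\kappa_m=\kappa_{gm}$ for $g\in G_x(\eps)$;
\item[(Q2)] $\kappa_{m+u}=\psi\bigl(-\int_m^{m+u}\alpha\bigr)\,\kappa_m\,\omega_T(u)$ for $u\in T_x(\rho)$, where the integral is taken formally along the segment;
\item[(Q3)] $\bigoplus_m\kappa_m:\bigoplus_m\mathcal E_x\to Q_x$ is bijective, where one $m$ is taken in each box.
\end{enumerate}
\end{definition}

For the proof of Theorem \ref{thm:step} we need four lemmas.

\begin{lemma}\label{lem:coord}
Let $\Phi$ be a regular change of coordinates, and transport $\omega_T$ by its linear part $\Phi_1$. Then $\Phi$ preserves the conditions (Q1)--(Q3).
\end{lemma}

\begin{proof}
For $m\in T_x(\eps)$ and $u\in T_x(\rho)$, regularity gives
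$$\Phi(m+u)-\Phi(m)-\Phi_1u\in T_x(\rho+\eps/2).$$
So $\Phi$ permutes the boxes. Since $\eps\gg\beta$, vectors in $T_x(\rho+\eps/2)$ act trivially on $\mathcal E_x$ and pair into $\mathfrak p_F$ with $T_x(\rho)$. By Stokes' formula, the integrals of $\alpha$ over the image of a segment and over the segment with the same ends differ by an element of valuation at least $2\rho+\eps/2-r-C\delta$. This number is positive, so (Q2) is preserved.
\end{proof}

The same estimate applies to the path traced by a one-parameter subgroup. Thus (Q1) and (Q2) give, for $b\in\g_x(\rho)$,
\begin{equation}\label{eq:act}
\exp(b)\kappa_m=\psi\bigl(-(\mu(m),b)\bigr)\,\kappa_m\,\omega_T(b\cdot0),
\end{equation}
where $b\cdot m$ is the value at $m$ of the vector field of $b$, and $(\mu(m),b)=\alpha(b\cdot m)$.

\begin{lemma}\label{lem:exist}
A tame $\omega$ defines a quantization $Q$ of the germ of $M$ at $z$, with $A^z_x\cong(\pi\otimes Q_x)_{G_x(\eps)}$ as coefficient systems. If $z=f$, then every tame action on $\omega_T$ arises from a tame $\omega$.
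\end{lemma}

\begin{proof}
\emph{Step 1. Quantization of $G\times\Xi$ near $(1,z)$, with the form \eqref{eq:alpha}.}

Its tangent space is $\tilde T=\g\oplus\g\oplus W$. Its Heisenberg representation is $\tilde\omega=\Sc(\g)\otimes\omega$, where
$$(\tilde\omega(b,0,0)\phi)(a)=\psi\bigl(-\tfrac12(\xi,[b,a])\bigr)\phi(a-b),\qquad(\tilde\omega(0,\zeta,0)\phi)(a)=\psi((\zeta,a))\phi(a).$$
The space $\tilde{\mathcal E}_x$ is $\mathbb C[\g_x(\rho)/\g_x(\rho^*)]\otimes\omega^{W_x(\rho^*)}$. Consider the measures on $G_x(\eps)$ on which $G_x((r-\eps)+)$ acts by $\psi(-(\xi,\log\cdot))$. Let $\tilde Q_x$ be the tensor product of this space with the eigenspace of the ball $w+W_x(\eps)$ in $\omega$. Put
$$\tilde\kappa_{(g,\xi_1,w_1)}(\phi\otimes u)=\int_\g\phi(a)\,\psi((\xi_1,a))\,\delta_{g\exp a}\,da\ \otimes\ \omega(w_1)u.$$

Property (Q1) is clear. Property (Q3) is the decomposition of $\tilde Q_x$ by cosets of $G_x(\rho)$, and then by characters of $\g_x(\rho^*)\times W_x(\rho^*)$.

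It suffices to check (Q2) for a step in each of the three variables, since the area of a triangle in a box gives the Heisenberg cocycle. For $\xi_1$ and $w_1$ it is immediate. For the step from $g$ to $g\exp b$, substitute $\exp b\exp a=\exp a'$. Then $a=a'-b-\frac12[b,a']+\cdots$. The higher terms do not affect the integrand, and in the bracket term we may replace $\xi_1$ by $\xi$. So $\tilde\kappa$ is multiplied on the right by $\psi(-(\xi_1,b))\tilde\omega(b,0,0)$, as required.

\emph{Step 2. Reduction by $L$.}

The group $L_x(\eps)$ acts on the germ by $(g,z_1)\mapsto(gl^{-1},lz_1)$. It acts on $\tilde Q_x$ by right translation tensored with $\omega$. Put $Q_x=(\tilde Q_x)_{L_x(\eps)}$. Then $(\pi\otimes Q_x)_{G_x(\eps)}=A_x^z$.

The group $L_x(\eps)$ acts trivially on $\g_x(\rho)/\g_x(\rho^*)$. Together with \eqref{eq:tame}, this shows that $l\tilde\kappa_m$ is a multiple of $\tilde\kappa_{lm}$, with equality for $l\in H$. The stabilizer of a box is $L_x(\rho)$. For $b\in\fl_x(\rho)$ and $m=(g,z_1)$, Step 1 and \eqref{eq:conj} give
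$$\exp(b)\tilde\kappa_m=\psi(z_1(b))\,\tilde\kappa_m\,\tilde\omega(j(b)),\qquad j(b)=(-b,[b,\xi],u_b+A_bw).$$
Taking $b\in\fl_x(\rho^*)$, we see that only the boxes that meet $G\times Z$ contribute to $Q_x$. By Proposition \ref{prop:good}(4), their orbits correspond to the boxes of $M$. Each orbit contributes the coinvariants of $\tilde{\mathcal E}_x$ under $j(\fl_x(\rho))$.

The subspace $I=j(\fl)$ is isotropic and is a direct summand over $\mathcal O_E$. We have $T=T_zM=I^\perp/I$. So $\omega_T=\tilde\omega_I$, and the coinvariants above map isomorphically onto $\mathcal E_x$. For $m\in M$, let $\kappa_m$ be induced by $\tilde\kappa_{\tilde m}$, where $\tilde m\in G\times S$ is a lift of $m$ in our ball. The lift is unique up to $H_x(\eps)$, so $\kappa_m$ is well defined. We have just proved (Q3). Conditions (Q1) and (Q2) are inherited, because $\alpha$ pulls back to $\tilde\alpha$ on $G\times S$.

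Finally, the formula $\omega_T=(\Sc(\g)\otimes\omega)_I$ matches the compatible actions of $H'$ on $\omega$ with those on $\omega_T$. It matches the tame ones, since $H'_x(0+)$ acts trivially on $\g_x(r/2)/\g_x(r/2+)$.
\end{proof}

The operator $\varpi^r\ad\xi$ is invertible on the lattice in $\q$. So $Y$, with the restriction of $\alpha$, is a $G'$-germ. Also $(b,m)\mapsto\exp(b)m$ is a regular isomorphism from $\q\times Y$ to the germ of $M$.

\begin{lemma}\label{lem:cross}
A quantization $Q$ of the germ of $M$ defines a quantization $Q^Y$ of $Y$, with
$$(\pi\otimes Q_x)_{G_x(\eps)}\cong(\J_\lambda(\pi)\otimes Q^Y_x)_{G'_x(\eps)}$$
as coefficient systems.
\end{lemma}

\begin{proof}
Let $y\in\B(G')$ be the point whose valuation is $v_{x,r}-i\gamma/2$ on the $i$-eigenspace of $\ad h'$. It differs from $v_{x,r}$ by less than $\beta$. At $y$ the element $f'$ has valuation at least $-r+\gamma=-t$. Hence
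\begin{equation}\label{eq:mom}
\mu(m)\in\lambda+\g'_{y,-t}\qquad\text{for all }m\in Y_x(\eps).
\end{equation}

The symplectic form on $\q z\cong\q$ is $-(\xi,[a,b])$. Define $\sigma=((\ad\lambda)^{-1}\ad\xi)^{1/2}$ on $\q$ by the binomial series. It is $H'$-equivariant and independent of $x$. It satisfies $(\lambda,[\sigma a,\sigma b])=(\xi,[a,b])$, and $\sigma-1$ strictly increases $v_y$. So we can write
$$\omega_T=(\omega_\lambda^\vee\circ\sigma)\otimes\omega_{T_zY},$$
where $\vee$ denotes the smooth dual. This defines a tame action of $H'$ on the second factor. Accordingly $\mathcal E_x=\mathcal E^\q_x\otimes\mathcal E^Y_x$. The space $\mathcal E_x^\q$ is the direct sum of the translates of $\eta_y^\vee$ by $\q_x(\rho)/\q_{y,r/2}$. Put
$$Q^0_x=\sum_{m\in Y_x(\eps)}\kappa_m(\eta^\vee_y\otimes\mathcal E^Y_x).$$
By (Q2) and (Q3), this is a direct sum over the boxes of $Y$. It is stable under $G'_x(\eps)$. By \eqref{eq:act} and \eqref{eq:mom}, $K_y$ acts on each summand through its representation $\eta^\vee_y$.

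Every box of $M$ is the translate, by a unique class in $\q_x(\eps)/\q_x(\rho)$, of a unique box that meets $Y$. Together with \eqref{eq:act}, this shows that $Q_x$ is induced from the representation $Q^0_x$ of $G'_x(\eps)K_y$.

Put $Q^Y_x=(Q^0_x\otimes\eta_y)_{K_y}$. Contracting $\eta_y^\vee$ with $\eta_y$ turns the maps $\kappa_m$, for $m\in Y_x(\eps)$, into maps $\mathcal E^Y_x\to Q_x^Y$. They satisfy (Q1)--(Q3). By Frobenius reciprocity, $c\otimes(\phi\otimes u)\mapsto c(u)\otimes\phi$ is an isomorphism
$$(\cC_y\otimes Q^Y_x)_{G'_x(\eps)}\to(\pi\otimes Q_x)_{G_x(\eps)}.$$
The pairing between $\omega_\lambda^\vee$ and $\omega_\lambda$ is invariant and independent of $x$. So these maps are compatible with $H'$ and with the transition maps. The subgroup $G'_{y,t+}\subset G'_x(\eps)$ acts on $Q_x^Y$ by $\varphi_\lambda^{-1}$. By Proposition \ref{prop:J}(1) we may therefore replace $\cC_y$ by $\J_\lambda(\pi)$.
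\end{proof}

The last lemma is the symplectic slice theorem with control of denominators.

\begin{lemma}\label{lem:moser}
There is a regular $G'$-equivariant isomorphism $\Phi$ from the germ of $M'$ at $f'$ to $Y$, and a function $\ell$ with $\varpi^r\ell$ regular, such that
$$\Phi^*\alpha=\alpha'+d\ell,\qquad \ell(\exp(a)m)=\ell(m)+(\lambda_z,a).$$
\end{lemma}

\begin{proof}
We use Moser's argument. Choose a regular map $i:S'\to Y$ whose derivative is given by (G3), and put $\Phi_0[g,s]=g\,i(s)$. This is a regular equivariant isomorphism. The invariant forms $\Omega_0=d\alpha'$ and $\Omega_1=\Phi_0^*d\alpha$ agree at the origin, and hence at the points of its orbit. The radial homotopy along the fibers $S'$ gives an invariant $1$-form $\theta$ with $d\theta=\Omega_1-\Omega_0$, vanishing to second order at the origin.

Put $\Omega_s=\Omega_0+s\,d\theta$, and define a vector field $X_s$ by $\Omega_s(X_s,\cdot)=-\theta$. It is invariant and vanishes to second order. Its formal flow at time $1$ pulls $\Omega_1$ back to $\Omega_0$. Let $\Phi$ be the composite of this flow and $\Phi_0$.

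We check regularity. In degree $k$, the homotopy formula divides by an integer that is at most $k+1$. So $X_s$ becomes integral after the coordinates are rescaled by an element of valuation $C\delta$. The flow sends a coordinate $u$ to
$$\sum_j\frac{s^j}{j!}\bigl((\partial_s+X_s)^ju\bigr)\big|_{s=0}.$$
The part of $X_s$ of degree $k$ has degree at most $k-2$ in $s$. Hence only $j\le k-1$ contributes to the terms of degree $k$ of the flow. Since $v(j!)\le j\delta$, the flow is regular.

The form $\Phi^*\alpha-\alpha'$ is closed and invariant. Let $\ell$ be its primitive that vanishes at the origin. The derivative of $\ell$ along $a\in\g'$ is constant, and at the origin it equals $(\xi-f',a)=(\lambda_z,a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
By Lemmas \ref{lem:exist} and \ref{lem:cross}, $A^z_x\cong(\J_\lambda(\pi)\otimes Q^Y_x)_{G'_x(\eps)}$. Transport $\omega_{T_zY}$ to $T_{f'}M'$ by the linear part of $\Phi$. By Lemma \ref{lem:exist}, applied to $D_z$, it comes from a tame Weil representation $\omega_z$. Let $(Q',\kappa')$ be the corresponding quantization, and put $\varphi=\varphi_{\lambda_z}$. Consider the rule
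$$\kappa'_m(u)\mapsto\psi(\ell(m))\,\kappa^Y_{\Phi(m)}(u).$$
By Lemmas \ref{lem:coord} and \ref{lem:moser} it respects (Q2). By (Q3) it defines an isomorphism of $H'$-equivariant coefficient systems $Q'\to Q^Y$. By (Q1) it identifies $Q^Y_x$ with $Q'_x\otimes\varphi^{-1}$ as a representation of $G'_x(\eps)$.

The character $\varphi$ is trivial on $U'$. It is trivial on the groups $H'_x(0+)$, because $\lambda_z\perp\h'$. So $\omega_z\otimes\varphi|_{L_z}$ is tame. We have shown that $A^z$ is the system $A^{f'}$ of the datum $D_z$, formed from this Weil representation and from $\J_\lambda(\pi)\otimes\varphi^{-1}$. The latter representation has depth less than $r$. Theorem \ref{thm:loc} for $D_z$ therefore gives
$$H^{H'}_*(\B(H'),A^z)\cong H_*(L_z,\J_\lambda(\pi)\otimes\omega_z).$$
Theorem \ref{thm:loc} for $D$ completes the proof.
\end{proof}

\section{Reduction to depth zero}\label{sec:red}

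A \emph{reduction sequence} consists of subgroups $G=G_0\supsetneq\dots\supsetneq G_n=G^0$, generic elements $\lambda_i\in\operatorname{Lie}G_{i-1}$ with centralizer $G_i$, and a central element $\zeta\in\operatorname{Lie}G^0$. An irreducible representation $\pi$ \emph{belongs} to the sequence if
$$\pi^0:=\J_{\lambda_n}\cdots\J_{\lambda_1}(\pi)\otimes\varphi_\zeta^{-1}$$
is non-zero and has depth zero. Then $\pi^0$ is irreducible, by Proposition \ref{prop:J}(2). The following theorem contains Theorem \ref{A}.

\begin{theorem}\label{thm:main}
Let $D$ be a spherical datum with a model of type $(D_0,d)$, and let $\omega$ be tame. Assume $p>Nv(p)$, where $N$ depends only on the type.
\begin{enumerate}
\item Every irreducible representation of $G$ belongs to a reduction sequence.
\item For each reduction sequence there are finitely many spherical data $D_j$ for $G^0$, each conjugate to an iterated descendant of $D$, and tame Weil representations $\omega_j$, such that
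$$H_*(L,\pi\otimes\omega)\cong\bigoplus_jH_*(L_j,\pi^0\otimes\omega_j)$$
for every $\pi$ that belongs to the sequence.
\end{enumerate}
\end{theorem}

\begin{proof}
We will apply Theorem \ref{thm:step} at most $\dim G+\dim H$ times in succession. By (G2) only finitely many types occur, so we can choose $\eps,\beta,\gamma$ and $N$ once for all of them. Note that $\J_{\lambda+\zeta_0}(\pi\otimes\varphi_{\zeta_0})=\J_\lambda(\pi)\otimes\varphi_{\zeta_0}$ for central $\zeta_0$.

(1) Choose a central $\zeta_0$ that minimizes the depth of $\pi\otimes\varphi_{\zeta_0}^{-1}$. If this depth is zero, take $n=0$. Otherwise apply Proposition \ref{prop:J}(4) to this twist. The resulting $\lambda$ is not central, since a further twist would then lower the depth. Put $\lambda_1=\lambda+\zeta_0$ and continue with $\J_{\lambda_1}(\pi)$.

(2) We use induction on $\dim G+\dim H$. If $n>0$, let $r_1$ be the depth of $\lambda_1$ and $\zeta_0$ its component in the center of $\g$. If $n=0$, put $r_1=0$ and $\zeta_0=\zeta$. Then $\pi\otimes\varphi_{\zeta_0}^{-1}$ has depth at most $r_1$.

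For central $\zeta'\in\h^\perp$, a twist of $\pi$ by $\varphi_{\zeta'}$ can be absorbed in the tame representation $\omega$. So we may assume that $\zeta_0$ has the largest valuation in its class modulo such $\zeta'$.

\emph{Case 1. $v(\zeta_0)\ge-r_1$ and $n=0$.} Then $\varphi_\zeta$ has depth zero. Take the single datum $D$, with $\omega\otimes\varphi_\zeta$.

\emph{Case 2. $v(\zeta_0)\ge-r_1$ and $n>0$.} Then $\pi$ has depth at most $r_1$. Apply Theorem \ref{thm:step} with $r=r_1$. By Proposition \ref{prop:J}(3), only those $z$ contribute for which $\lambda_z$ is close to a conjugate of $\lambda_1$. For these, take $\lambda(z)$ to be that conjugate. After conjugation, each term is the homology of $\J_{\lambda_1}(\pi)$ for a datum with group $G_1\subsetneq G$. The induction hypothesis applies.

\emph{Case 3. $v(\zeta_0)<-r_1$.} Then $\pi$ has depth $r=-v(\zeta_0)$. Regard $\zeta_0$ as generic of depth $r$. The natural map $\J_{\zeta_0}(\pi)\to\pi$ is non-zero, so it is an isomorphism. As in Case 2, the homology is a sum of homologies of $\pi$ for the data $D_z$ with $\lambda_z$ central and close to $\zeta_0$. If such a datum had $\h'=\h$, then $\lambda_z\in\h^\perp$, contrary to the choice of $\zeta_0$. So $\dim H'<\dim H$, and the induction hypothesis applies.
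\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
In this proof the bounds may depend on $F$. By Proposition \ref{prop:good}, the number of data $D_j$ is bounded. So it suffices to bound the homology of $\pi^0$ for one of them.

Apply the first isomorphism of Theorem \ref{thm:loc} with $r=1$. It gives a complex with one term for each orbit of cells in $\B(H_j)$. The groups $H_j$ belong to finitely many isomorphism classes and the vertices are rational, so the number of terms is bounded. Each term is a quotient of a space
$$(\pi^0)^{G^0_{y,1+}}\otimes\omega_j^{W_{x,1}(1+)}.$$
The dimension of the second factor is bounded in terms of $\dim W$ and the residue field. There are finitely many conjugacy classes of twisted Levi subgroups $G^0$, and of subgroups $G^0_{y,1+}$ in each of them. So the first factor is bounded by Bernstein's uniform admissibility theorem \cite{Ber}.
\end{proof}

\appendix
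\section{Slices over the ring of integers}\label{app}

In this appendix we prove Proposition \ref{prop:good}. For $s\in S_x(0)$, act on $s$ by $\varpi^{r/2}\in\mathbb G_m(E)$ and take the image in $(S/\!/H)(\mathcal O_E)$. Let $c(s)$ be its reduction. It does not depend on $x$, and it takes a number of values that is bounded in terms of $F$ and the type.

\begin{lemma}\label{lem:lift}
For every rational $x$ and every $s\in S_x(0)$ there is a good point $z\in S_x(0)$ with $c(z)=c(s)$.
\end{lemma}

\begin{proof}
Work in the model of $(x,r)$, with $\varpi^{r/2}$ a power of a root of $\varpi$. This model is $D_0\otimes\mathcal O_E$, with an action of $\Sigma=\operatorname{Gal}(E/F)$ that multiplies the pairings by roots of unity. The assertion concerns only this object, so it makes sense over any Henselian valued field.

\emph{Step 1. The case of residue characteristic zero.}

Here $\mathcal O_E$ contains a $\Sigma$-stable coefficient field $k_E$. The action of $\Sigma$ is given by a cocycle with values in the $\mathcal O_E$-points of the smooth group $\operatorname{Aut}(D_0)\times\mathbb G_m$. Since $|\Sigma|$ is invertible, Hensel's lemma shows that the cocycle is cohomologous to its reduction, by an element congruent to $1$. So we may assume that the model and the action come from $k_E$. It suffices to make all choices over $k_E$, equivariantly for $\Sigma$.

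The reduction of $s$ is fixed by $\Sigma$. By \cite{Kem}, the optimal cocharacters that drive it to the closed orbit in its orbit closure form a $\Sigma$-stable torsor under a unipotent group. This torsor has a fixed point. The corresponding limit is a $\Sigma$-fixed point $z$ with closed orbit.

Let $P$ be a complement to the tangent space of this orbit, stable under $H'$ and $\Sigma$. Then (G1) is Luna's theorem \cite{Lu}. The $H'$-invariant triples through $f'$ also form a torsor under a unipotent group, so one of them is compatible with $\Sigma$. Non-zero elements of $k_E$ are units, which gives the assertion on eigenvalues in (G2).

Over an algebraically closed field there are finitely many conjugacy classes of stabilizers $H'$. For each of them there are finitely many pairs $(G',\iota')$ up to conjugacy by the centralizer of $H'$. These determine $P$ and $V'$ up to isomorphism. This gives the finite list of data in (G2), after a finite extension of $k_E$.

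For (G3), both tangent spaces receive a map from $\g'$ with kernel $\h'$. Under both maps the symplectic form pulls back to $-(f',[a,b])$, and in both cases the symplectic normal space is $V'$. By complete reducibility, both spaces are equivariantly isomorphic to
$$(\g'/\g'^{f'})\oplus(\g'^{f'}/\h')\oplus(\g'^{f'}/\h')^*\oplus V',$$
compatibly with the forms and with the maps from $\g'$.

\emph{Step 2. The case of large $p$.}

Suppose that the lemma fails for some type. Then for every $n$ there is an example with $p>n$ in which no point satisfies (G1)--(G3), with the list of data from Step 1, over an extension of degree at most $n$. An ultraproduct of these examples is Henselian of residue characteristic zero, so Step 1 applies to it. Its conclusion is witnessed by a finite extension and by finitely many matrices and polynomials over the valuation ring, subject to polynomial identities and invertibility conditions. By \L o\'s's theorem, such witnesses exist for infinitely many $n$, over extensions of a fixed degree. This is a contradiction.
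\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Choose one good point for each value of $c$, taking $f$ for the value $c(f)$. Consider the $F$-points of their geometric $H$-orbits that lie in $S_x(0)$ for some $x$. Let $\cZ_r$ be a set of representatives for their $H(F)$-orbits. Its size is bounded, because $H^1(F,H')$ is finite and $H'$ runs over finitely many isomorphism classes. This gives (1).

For the rest we may assume that $x$ and $a$ have denominators prime to $p$. After a tame extension $E_1$, we may then conjugate $x$ to the point of (G1). By (G1) and Hensel's lemma, $P/\!/H'\to S/\!/H$ identifies the residue class of the origin with the residue class $c(z)$. Over these classes, $H\times^{H'}(z+P)\to S$ is bijective on $E_1$-points and on $\mathcal O_{E_1}$-points.

So every $s\in S_x(0)$ with $c(s)=c(z)$ is uniquely of the form $z_1+n$. Here $z_1$ lies in the geometric orbit of $z$, and $n$ lies in the transported slice and has unstable reduction. Both are integral at $x$. By uniqueness both are defined over $F$.

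An integral point of $H/H'$ lifts to an integral point of $H$ after an unramified extension of bounded degree. This has two consequences. First, every point of $\cZ_r$ is good: the objects in (G1)--(G3) are $H'$-invariant, so their transports are again defined over $F$. Second, if $z\in S_x(0)$, then $x$ is conjugate under $H'(E_1)$ to the point of (G1). Being Galois fixed, $x$ lies in $\B(H')$. The reverse inclusion is clear. This proves (2) and (3).

Finally, by \eqref{eq:GG} and (G1), the map $L\times^{H'}(z+P)\to Z$ is \'etale over $\mathcal O_{E_1}$ at $z+n$. So it is bijective on balls of positive radius around this point. Taking Galois fixed points gives (4), since a group of order prime to $p$ has trivial cohomology with coefficients in a pro-$p$ group.
\end{proof}

\begin{thebibliography}{AFMO}
\bibitem[AFMO]{AFMO} J. Adler, J. Fintzen, M. Mishra, K. Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
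\bibitem[AS]{AS} A. Aizenbud, E. Sayag, \emph{Homological multiplicities in representation theory of $p$-adic groups}, arXiv:1709.09886.
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[Ber74]{Ber} J. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. 8 (1974).
\bibitem[BB97]{BB} M. Bestvina, N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).
\bibitem[BS20]{BS} M. Bestvina, G. Savin, \emph{Bounded contractions for affine buildings}, Proc. Amer. Math. Soc. 148 (2020).
\bibitem[BKV16]{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).
\bibitem[Dag]{Dag} S. Dagan, \emph{Bound on multiplicities of symmetric pairs over $p$-adic fields}, arXiv:2508.19738.
\bibitem[DF]{DF} J.-F. Dat, J. Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\mathbb Z}[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
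\bibitem[GG02]{GG} W. L. Gan, V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002), no. 5.
\bibitem[HL12]{HL} J. Hakim, J. Lansky, \emph{Distinguished tame supercuspidal representations and odd orthogonal periods}, Represent. Theory 16 (2012).
\bibitem[HM08]{HM} J. Hakim, F. Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008), no. 2.
\bibitem[Kem78]{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[KM03]{KM} J.-L. Kim, F. Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. 125 (2003).
\bibitem[Lo06]{Lo1} I. Losev, \emph{Symplectic slices for actions of reductive groups}, Sb. Math. 197 (2006).
\bibitem[Lo07]{Lo2} I. Losev, \emph{On fibers of algebraic invariant moment maps}, arXiv:math/0703296.
\bibitem[Lu73]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
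\bibitem[MVW87]{MVW} C. M\oe glin, M.-F. Vign\'eras, J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291 (1987).
\bibitem[MW87]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
\bibitem[MP94]{MP1} A. Moy, G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).
\bibitem[MP96]{MP2} A. Moy, G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).
\bibitem[NV21]{NV} P. Nelson, A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem[Pra]{Pra} D. Prasad, \emph{Ext-analogues of branching laws}, arXiv:1306.2729.
\bibitem[Wa]{Wa} Z. Wang, \emph{Lusztig's Jordan decomposition and a finite field instance of relative Langlands duality}, arXiv:2406.17514.
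\bibitem[Yu01]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\end{thebibliography}
\end{document}
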